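\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Word maps and equidistribution]
{Word maps and equidistribution in groups of fixed type}
\author{Claude}
\date{Autonomous unpublished manuscript}

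\begin{abstract}
The values of a power word are unevenly distributed in finite simple
groups. A question attributed to Larsen and Shalev asks whether every
other word is equidistributed in the groups of a fixed Lie type.

We give a positive answer, in large characteristic, for all but finitely
many types. The list of types left open does not depend on the word, and
consists of $B_2$ and finitely many $A_r$. The main result is geometric:
on a simply connected complex group of any other type, a word map has
geometrically irreducible generic fiber unless the word is a proper power.

The proofs use covers of tori, degenerations along trivalent graphs, an
argument from the spectral theory of periodic matrices, and Cauchy
estimates.

\bigskip

Contents:

1. Introduction

2. Word maps and covers of tori

3. Special word values in $\SL_4$, $\Sp_6$ and $G_2$

4. Orthogonal, symplectic and exceptional groups

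5. Special linear groups, I: extensions and ramification

6. Special linear groups, II: growth at infinity

7. Finite simple groups
\end{abstract}

\maketitle

\section{Introduction}

A polynomial in several variables over a large finite field takes almost
all values about equally often, unless it is composite. This classical
consequence of the theorems of Bertini and Lang--Weil has a conjectural
counterpart in group theory, in which polynomials are replaced by words
and finite fields by finite simple groups.

Let $w\ne 1$ be an element of the free group $F=F_d$ on $x_1,\ldots,x_d$.
For a group $G$, substitution defines the word map $w\colon G^d\to G$.
For a finite group $\Gamma$ put
\[
\delta_w(\Gamma)=\sum_{g\in\Gamma}
\Bigl|\frac{|w^{-1}(g)|}{|\Gamma|^d}-\frac1{|\Gamma|}\Bigr|.
\]
The word is \emph{equidistributed}, or almost uniform, on a family of
groups if $\delta_w(\Gamma)\to0$ as $|\Gamma|\to\infty$ in the family.
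A \emph{proper power} $w=v^k$, $k\ge2$, is not equidistributed on the
Chevalley groups of any given type, since for suitable $q$ a positive
proportion of the elements are not $k$th powers. Is this the only
obstruction?

For Chevalley groups of fixed type, this is Question~4.1 of Bandman and
Kunyavski\u\i\ \cite{BK}, who attribute it to Larsen and Shalev. See also
\cite[Problem~4.7]{Sh} and \cite[Question~3.1]{L1}. Larsen, Shalev and
Tiep \cite[Theorem~2]{LST} showed that in bounded rank the problem is a
geometric one. It asks whether the word map of a simply connected
algebraic group has geometrically irreducible generic fiber.

Positive answers are known for particular classes of words. Garion and
Shalev \cite{GS} treated the commutator. Products of two non-trivial
words in disjoint variables were treated in \cite{LS, LST}, and the
geometric statement was extended by Hrushovski to products of two dominant
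maps (see \cite{BG}). Words which are primitive in $F/[F,F]$ are covered
by \cite{LST}, and Larsen \cite{L2} proved that, for a given type and
characteristic, a random word is equidistributed with probability tending
to $1$. For $\SL_2$ there are further results in \cite{BGG, BK}. To our
knowledge, there was no algebraic group for which the question had been
answered for all words.

Our first result does this for the exceptional groups and for most
classical groups.

\begin{thm}\label{main}
Let $G$ be a simply connected almost simple group over $\C$ of type $B_r$
or $C_r$ $(r\ge3)$, $D_r$ $(r\ge4)$, $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$.
If $w\ne1$ is not a proper power, then the generic fiber of
$w\colon G^d\to G$ is geometrically irreducible.
\end{thm}

The hypothesis on $w$ is necessary. A general element of a group of rank
$r$ has $k^r$ distinct $k$th roots, so the general fiber of $v^k$ is
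disconnected.

The starting point is the idea behind the irreducibility theorem of
Larsen and Shalev \cite[Theorem~3.3]{LS}. Reducibility of the fibers is
measured by a finite cover; a cover which is compatible with enough
translations must be an isogeny; and isogenies can then be ruled out. In
\cite{LS} the translations come from writing the word as a product of two
disjoint words. A general word has no such decomposition. We pass instead
to a cover of the maximal torus, and obtain the translations from
\emph{subgroups} which are products.

A torus is not simply connected, and proper powers do give rise to
non-trivial isogenies. To exclude these for other words we need a second
idea. We degenerate a representation of $F$ in such a way that $w$ turns
into a product of $2\times2$ matrices in which inverses are replaced by
transposes. No cancellation survives in this product, and the period of
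the word can be read off by Fourier analysis.

The group $\SL_n$ has no proper semisimple subgroup of maximal rank, and
requires a further argument.

\begin{thm}\label{linear}
Let $w\ne1$ be a word which is not a proper power. The generic fiber of
$w\colon\SL_n^d\to\SL_n$ over $\C$ is geometrically irreducible in each of
the following cases:

(i) $n\ge1300$;

(ii) $n\ge4$ and $w\notin[F,F]$.
\end{thm}

The point of (i) is that the bound does not depend on $w$; we have not
tried to optimize it. For finite groups we deduce the following.

\begin{cor}\label{finite}
Let $\Phi$ be an irreducible root system other than $B_2$ and $A_r$ with
$r<1299$, and let $w\ne1$ be a word which is not a proper power. There
are constants $p_0$ and $c$, depending only on $w$ and $\Phi$, such that
every finite simple group $\Gamma$ of Lie type $\Phi$, twisted or not,
over a field $\F_q$ of characteristic at least $p_0$ satisfies
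\[
\delta_w(\Gamma)\le c\,q^{-1/2}.
\]
\end{cor}

For example, a word is equidistributed on the groups $E_8(p)$, $p$ prime,
if and only if it is non-trivial and not a proper power.

These results fall short of the full question in two ways. Finitely many
types remain, among them $A_1$, and for a given word and type finitely
many characteristics remain. In particular we prove nothing about the
Suzuki and Ree groups.

\begin{prob}
Does Theorem~\ref{main} hold for $\Sp_4$ and for all $\SL_n$? Does it hold
in every characteristic?
\end{prob}

The paper is arranged as follows. Section~2 constructs the covers and
shows that they are usually isogenies. Section~3 contains the
degeneration, and Section~4 combines the two to prove Theorem~\ref{main}
and Theorem~\ref{linear}(ii). Sections~5 and~6 deduce
Theorem~\ref{linear}(i) from the symplectic case. Corollary~\ref{finite}
is proved in Section~7.

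\section{Word maps and covers of tori}

In this section we attach to $w$ a finite cover of a maximal torus and
study its branch locus. Until Section~7 the ground field is $\C$, and
$w\ne1$ is not a proper power. Adding a variable if necessary, we assume
$d\ge2$. We use throughout Borel's theorem \cite{Bo} that the word map of
a non-trivial word on a semisimple group is dominant.

Let $f\colon X\to Y$ be a dominant morphism of normal irreducible
varieties. Its \emph{Stein cover} is the normalization of $Y$ in $\C(X)$.
This is a finite cover of $Y$ through which $f$ factors, and the map from
$X$ to it has geometrically irreducible generic fiber. The cover is
trivial if and only if the generic fiber of $f$ is geometrically
irreducible, or equivalently the general fiber is irreducible
\cite[4.5.9, 9.7.7]{EGA}. Stein covers are compatible with products. If
$f'\colon X'\to Y'$ is another such morphism, a map $X'\to X$ lying over a
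finite surjection $Y'\to Y$ induces a finite surjection of Stein covers.

Let $G$ be simply connected and semisimple, with maximal torus $T$ and
Weyl group $W$. The variety $Y=T/W$ of semisimple classes is an affine
space, with the fundamental characters as coordinates, and the centralizer
of a regular element of $T$ is $T$ \cite{St}. Let $\chi\colon G^d\to Y$
be the word map followed by $G\to Y$, and let $Z\to Y$ be its Stein cover.
These depend only on the conjugacy class of $w$. The ring $\C[Z]$ is the
integral closure of $\C[Y]$ in $\C[G^d]$. Its elements take finitely many
values on each fiber of $\chi$, so they are invariant under conjugation.

\begin{lemma}\label{criterion}
If $Z=Y$, then the generic fiber of $w\colon G^d\to G$ is geometrically
irreducible.
\end{lemma}

\begin{proof}
For general $t\in T$, the fiber of $\chi$ over the class of $t$ is
irreducible. Conjugation makes $G\times w^{-1}(t)$ a $T$-torsor over this
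fiber. As $T$ is connected, $w^{-1}(t)$ is irreducible.
\end{proof}

Now put
\[
X_G=\{(x,t)\in G^d\times T : t \text{ is regular and conjugate to } w(x)\}.
\]
This is a $W$-torsor over a dense open subset of $G^d$. It is smooth, and
each of its components dominates $T$.

Let $\Psi$ be a closed subsystem of the roots, and let $H$ be the simply
connected cover of the corresponding semisimple subgroup. We call $\Psi$
\emph{large} if no root of $G$ is orthogonal to it. In that case a general
element of the maximal torus of $H$ is regular in $G$. Hence a dense open
subset of $X_H$ maps to $X_G$, equivariantly for $W(\Psi)$.

\begin{lemma}\label{weyl}
If $G$ has no factor of type $B_2$, then $X_G$ is irreducible.
\end{lemma}

\begin{proof}
We use induction on $\dim G$, and may assume that $G$ is almost simple.
Let $W'$ be the stabilizer of a component; we must show that $W'=W$. By
induction, $W'$ contains a conjugate of $W(\Psi)$ for each proper large
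subsystem $\Psi$ with no factor $B_2$.

Moreover, $W'$ fixes no non-trivial character of $T$. Such a character
would descend to a non-constant rational function on $G^d$. This function
and its inverse would be integral over $\C[Y]$, hence regular, whereas
$\C[G^d]$ has only constant units.

This settles $A_1$. It also settles $A_r$ $(r\ge2)$ and $E_6$, because the
large subsystems $A_{r-1}$ and $D_5$ give maximal subgroups of $W$ which
fix a non-trivial character.

For $C_r$ we use $A_{r-1}$ and $A_1^r$, and for $D_r$ we use $A_{r-1}$ and
$D_2D_{r-2}$. In both cases $W'$ maps onto $S_r$ and contains a change of
one sign, respectively two signs, so $W'=W$. For $B_r$, the subsystem
$D_r$ gives a subgroup of index $2$, and $B_1D_{r-1}$ gives an element
outside it. In the remaining cases $|W|$ is the least common multiple of
the orders $|W(\Psi)|$ for the following large subsystems:
\[
\begin{array}{ll}
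G_2:\ A_2,\ A_1A_1; & F_4:\ B_4,\ A_2A_2;\\
E_7:\ A_7,\ E_6,\ D_6A_1;\qquad & E_8:\ D_8,\ E_6A_2,\ A_4A_4.
\end{array}\qedhere
\]
\end{proof}

For $G$ as in the lemma, let $T'\to T$ be the Stein cover of $X_G\to T$.
The action of $W$ on $T$ lifts to $T'$. If $T'=T$, then every element of
$\C[Z]$ is a $W$-invariant element of $\C[T]$, so $Z=Y$.

\begin{prop}\label{isogeny}
Let $G$ be almost simple. The cover $T'\to T$ is \'etale if

(i) $G$ has type $B_r$ $(r\ge3)$ or $D_r$ $(r\ge4)$, or is exceptional; or

(ii) $G=\SL_n$ and $w\notin[F,F]$.
\end{prop}

\begin{proof}
(i) Let $\alpha$ be a long root. In these types, $\pm\alpha$ and the roots
orthogonal to $\alpha$ form a closed subsystem of maximal rank. Write the
corresponding group as $H=\SL_2\times H_2$, with maximal torus
$T_1\times T_2$. The map $T_1\times T_2\to T$ is an isogeny which takes
$T_1$ to $\alpha^\vee(\C^\times)$ and $T_2$ to $(\ker\alpha)^\circ$.

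A component of $X_H$ is a product, so its Stein cover is a product
$T_1'\times T_2'$. This maps onto $T'$. Hence the branch locus of
$T'\to T$ is contained in that of $T_1'\times T_2'\to T$. By purity, each
component $B$ of the former is a divisor. It follows that $B$ is either a
coset of $(\ker\alpha)^\circ$ or invariant under translation by
$\alpha^\vee(\C^\times)$.

This alternative holds for every long root. The corresponding coroots
generate $T$, so $B$ cannot be invariant under all of them. Thus $B$ is a
coset of $(\ker\alpha)^\circ$ for some long $\alpha$. There is a long root
$\beta\ne\pm\alpha$ not orthogonal to $\alpha$, and for $\beta$ both
alternatives fail. So the branch locus is empty.

(ii) As in \cite{L2}, substitute suitable powers of $t\in T$ for the
variables, to get $w=t^e$ with $e\ne0$. The isogeny $t\mapsto t^e$ then
factors through $T'$.
\end{proof}

\section{Special word values in $\SL_4$, $\Sp_6$ and $G_2$}

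We identify $\pi_1(T)$ with the coroot lattice. Fix a system of simple
roots, and for $C>1$ let $T_C$ be the set of $t\in T$ such that
$|\beta(t)|>C$ for every simple root $\beta$. The aim of this section is
the following result, through which the hypothesis on $w$ enters all our
proofs.

\begin{thm}\label{winding}
Let $G$ be $\SL_4$, $\Sp_6$ or $G_2$. Let $\alpha$ be the middle simple
root in the first case, and the long simple root in the other two. For
every $C$ there is a loop in $X_G$ whose image in $T$ lies in $T_C$ and
has class $\alpha^\vee$.
\end{thm}

We need two lemmas. The first is modelled on the theorems of Borg and
Hochstadt \cite{Bg, Ho}, in which closed spectral gaps force a periodic
potential to have a shorter period.

\begin{lemma}\label{borg}
Let $E$ be a finite set with a fixed point free involution
$e\mapsto\bar e$. Let $(e_j)_{j\in\Z}$ be a sequence in $E$ with least
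period $N$. Let $\cA$ be the variety of families $(A_e)\in\SL_2^E$ such
that $A_{\bar e}$ is the transpose of $A_e$. Then the function
$\tau=\tr(A_{e_1}\cdots A_{e_N})$ on $\cA$ has irreducible general fiber.
\end{lemma}

\begin{proof}
On the curve where all $A_e$ equal $\diag(s,s^{-1})$ we have
$\tau=s^N+s^{-N}$, so $\tau$ is dominant. As $\cA$ is a power of $\SL_2$,
it is dominated by an affine space. The Stein cover of $\tau$ is thus a
smooth affine curve dominated by $\A^1$, and so it is $\A^1$. Write
accordingly $\tau=P(Q)$, where $P$ has degree $k$. We must show $k=1$.

The connected group $\SO_2$ acts on $\cA$ by conjugation and preserves
$\tau$, hence $Q$. On the diagonal curve, $Q$ is therefore a polynomial in
$s+s^{-1}$. The extension $\C(s)/\C(s^N+s^{-N})$ is dihedral, and its
intermediate fields fixed by $s\mapsto s^{-1}$ are the fields
$\C(s^M+s^{-M})$ with $M\mid N$. After an affine change of $Q$, we get
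$Q=s^M+s^{-M}$ on this curve, where $N=kM$, and
$P(u+u^{-1})=u^k+u^{-k}$.

Suppose $\zeta^N=1$ and $\zeta^M\ne1$, and consider the point of the curve
with $s^2=\zeta$. There $P'(Q)=0$. So $\tau$ has a critical point, with
Hessian $P''(Q)\,dQ^2$ of rank at most $1$.

At this point $A_{e_1}\cdots A_{e_N}=\pm1$. Writing the product nearby as
$\pm\exp X$, we have
\[
\pm\tau=2+X_{11}^2+X_{12}X_{21}+\cdots.
\]
As local coordinates on $\cA$ we take the upper left entries
$a_e=a_{\bar e}$ and the upper right entries $b_e$ of the $A_e$. Then
$dX_{11}$ is a non-zero form in the $da_e$ while, up to non-zero factors,
\[
dX_{12}=\sum_{j=1}^N\zeta^j\,db_{e_j},\qquad
dX_{21}=\sum_{j=1}^N\zeta^{-j}\,db_{\bar e_j}.
\]
Since the Hessian has rank at most $1$, one of these two forms vanishes.
Their coefficients are complex conjugate, so both vanish. Thus
$\sum_{e_j=e}\zeta^j=0$ for every $e$.

It follows that the Fourier transform of the indicator function of
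$\{j\in\Z/N\Z: e_j=e\}$ is supported on the $M$th roots of unity. The
sequence has period $M$, and $k=1$.
\end{proof}

Let $G$ and $\alpha$ be as in Theorem~\ref{winding}. The longest element
$w_0\in W$ sends $\alpha$ to $-\alpha$. Choose a cocharacter $\mu$ with
$w_0\mu=-\mu$ which is zero on $\alpha$ and positive on the other simple
roots. It determines opposite parabolic subgroups $LU$ and $LU^-$, and
$S=[L,L]\cong\SL_2$. The elements of $G$ which invert $\mu$ form a coset
$L^*$ of $L$, and they interchange $U$ and $U^-$. Conjugation on $S$
defines a homomorphism $\theta\colon L\cup L^*\to\PGL_2$.

\begin{lemma}\label{triple}
There exist $g_1,g_2,g_3\in G$ and an involution $\iota\in\PGL_2$ such
that, for all $a\ne b$,
\[
g_a^{-1}g_b\in U n_{ab}U,\qquad n_{ab}\in L^*,\qquad \theta(n_{ab})=\iota.
\]
\end{lemma}

\begin{proof}
We first find $v\in U^-\cap UmU$ with $m\in L^*$ and $\theta(m)$ of order
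$2$. For a root $\delta$, a non-trivial element $u_{-\delta}$ of the root
group $U_{-\delta}$ lies in $U_\delta\, n_\delta\, U_\delta$, where
$n_\delta$ represents the reflection in $\delta$.

For $G_2$, let $\delta_1$ be the short simple root and $\delta_2$ the
highest root. Their root $\SL_2$'s commute. We take
$v=u_{-\delta_1}u_{-\delta_2}$ and $m=n_{\delta_1}n_{\delta_2}$. Then $m$
represents $-1\in W$. So $\theta(m)$ inverts a maximal torus of $\PGL_2$,
and has order $2$.

For the other two groups we use, for $z\ne0$, the matrix
\[
v_z=\begin{pmatrix}1&0&0\\1&1&0\\1&1-z&1\end{pmatrix}\in\SL_3.
\]
Its lower left minors are $1$ and $-z$. Hence $v_z=u\,m_z\,u'$ with $u,u'$
upper unitriangular and $m_z$ antidiagonal with middle entry $z$.

For $\SL_4$, place $\SL_3$ in the coordinates $1,2,4$, and take $v=v_{-1}$
and $m=m_{-1}$. Then $\theta(m)=\diag(-1,1)$.

For $\Sp_6$ we have $\alpha=2\epsilon_3$. Let $\SL_3$ act on the
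Lagrangian subspace with weights $\epsilon_1,\epsilon_3,-\epsilon_2$, and
dually on the opposite one. Put $\delta=\epsilon_1-\epsilon_2$. The
elements $u,u'$ lie in the unipotent radical of the standard parabolic
with Levi factor $\GL_2\times S$. This radical is normalized by
$u_{-\delta}$, and $m_z$ normalizes $U_\delta$. Thus $v=u_{-\delta}v_z$
lies in $UmU$ with $m=n_\delta m_z\in L^*$. Here
$\theta(m)=\diag(z,z^{-1})$, and we take $z=\sqrt{-1}$.

Now choose $n\in L^*$ and put $(g_1,g_2,g_3)=(1,n,nv)$. We may take
$n_{12}=n$, $n_{23}=m$, $n_{31}=n^{-1}$ and $n_{ba}=n_{ab}^{-1}$. Then
$\iota=\theta(n_{12}n_{23}n_{31})$ is an involution. Multiplying $g_2$ and
$g_3$ on the right by elements of $S$ does not change $\iota$, and allows
us to arrange that $\theta(n_{12})=\theta(n_{23})=\iota$. This forces
$\theta(n_{31})=\iota$.
\end{proof}

We can now construct the loop. Building a representation from triples of
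flags placed at the vertices of a trivalent graph is familiar from the
work of Fock and Goncharov \cite{FG}.

\begin{proof}[Proof of Theorem~\ref{winding}]
All involutions of $\PGL_2$ are conjugate, so we may identify $S$ with
$\SL_2$ in such a way that $\iota$ is the inverse transpose.

Identify $F$ with the fundamental group of a finite trivalent graph. Let
$E$ be its set of oriented edges, with $\bar e$ the reverse of $e$. The
conjugacy class of $w$ is represented by a closed path $e_1\cdots e_N$
with $e_{j+1}\ne\bar e_j$ for all $j\in\Z/N\Z$. Its least period is $N$,
because $w$ is not a proper power. Number the edges leaving each vertex by
$1,2,3$, and let $a(e)$ be the number of $e$. Then
$a(\bar e_j)\ne a(e_{j+1})$.

Choose signs $\varepsilon(e)=-\varepsilon(\bar e)$. For $(A_e)\in\cA$ and
$s>0$ put
\[
m_e=A_e\,n_{12}^{\varepsilon(e)},\qquad
h_e=g_{a(e)}\,\mu(s)\,m_e\,g_{a(\bar e)}^{-1}.
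\]
We have $m_{\bar e}=m_e^{-1}$, and $m_e$ inverts $\mu$, so
$h_{\bar e}=h_e^{-1}$. The $h_e$ therefore define a homomorphism
$F\to G$, that is, a point of $G^d$. The value of $w$ at this point is
conjugate to
\[
\prod_{j=1}^N\mu(s)\,y_j,\qquad
y_j=m_{e_j}\,g_{a(\bar e_j)}^{-1}\,g_{a(e_{j+1})}.
\]
By Lemma~\ref{triple}, $y_j\in U^-A_{e_j}z_jU$, where $z_j\in L$ is
independent of $(A_e)$ and $s$, and $\theta(z_j)=1$. So the $z_j$ are
central in $L$; let $z$ be their product.

Let $V_i$ be the fundamental module of highest weight $\omega_i$, and let
$c_i$ be the trace of $w$ on it. The top weight space of $\mu$ on $V_i$ is
the standard $S$-module if $\langle\omega_i,\alpha^\vee\rangle=1$, and a
trivial one-dimensional $S$-module otherwise. The compression of $y_j$ to
this space is $A_{e_j}z_j$. Hence, as $s\to\infty$,
\begin{equation}\label{leading}
c_i=s^{N\langle\omega_i,\mu\rangle}\,\omega_i(z)
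\bigl(\tau^{\langle\omega_i,\alpha^\vee\rangle}+O(s^{-1})\bigr),
\end{equation}
uniformly on compact subsets of $\cA$.

Outside a finite set of values, $\tau$ is a locally trivial fibration
\cite[Corollaire~5.1]{Ve}, and by Lemma~\ref{borg} its fibers there are
connected. For large $\varrho$ there is thus a loop in $\cA$ along which
$|\tau|=\varrho$ and $\tau$ has winding number $1$. Fix such a loop, and
then take $s$ large. Define $t^*\in T$ by $\omega_i(t^*)=c_i$. By
(\ref{leading}), $t^*$ differs from $\mu(s)^Nz\,\alpha^\vee(\tau)$ by a
factor close to $1$. So $t^*$ describes a loop of class $\alpha^\vee$,
which lies in $T_{2C}$ if $\varrho$ and then $s$ are large enough.

Finally, we may assume that $C$ is large. For $t\in T_C$ we have
$\tr(t|V_i)=\omega_i(t)(1+O(1/C))$. In logarithmic coordinates, the map
which sends $t$ to the element of $T$ with coordinates $\tr(t|V_i)$ is
thus a small holomorphic perturbation of the identity. It has a
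continuous right inverse $T_{2C}\to T_C$ close to the identity. Applying
this to $t^*$ gives a loop of regular elements, of class $\alpha^\vee$,
conjugate to the values of $w$.
\end{proof}

\section{Orthogonal, symplectic and exceptional groups}

Here we combine the results of the last two sections.

\begin{proof}[Proof of Theorem~\ref{main} and Theorem~\ref{linear}(ii)]
We show that $T'=T$. This gives $Z=Y$, and Lemma~\ref{criterion} applies.

Suppose first that $G$ is not symplectic. By Proposition~\ref{isogeny},
$T'$ is a connected covering space of $T$. Its fundamental group is a
$W$-stable subgroup of the coroot lattice which contains the image of
$\pi_1(X_G)$. The coroots of the long roots generate the coroot lattice.
So it is enough to find a loop in $X_G$ of class $\alpha^\vee$ for one
long root $\alpha$.

For $G_2$ this is Theorem~\ref{winding}. In all other cases there is a
closed subsystem $A_3$ consisting of long roots. Together with the roots
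orthogonal to it, it forms a large subsystem, with group
$H=\SL_4\times H_0$. Take the loop of Theorem~\ref{winding} in the first
factor of $X_H$, and a constant in the second. As $X_H$ is smooth, a small
perturbation moves this loop into the dense Zariski open subset which
maps to $X_G$. This is the required loop.

Now let $G=\Sp_{2m}$ with $m\ge3$, and let $\lambda_1,\ldots,\lambda_m$ be
the usual coordinates on $T$. For the group $\SL_2$, the cover $Z\to Y$ is
a polynomial map $\A^1\to\A^1$, by the argument at the start of
Lemma~\ref{borg}. The associated cover $T_1'$ of $\C^\times$ is its
normalized pullback by $\lambda\mapsto\lambda+\lambda^{-1}$. It is
therefore totally ramified over $\lambda=\infty$. For large $C$, the
preimage in $(T_1')^m$ of
\[
\Omega=\{t\in T: |\lambda_i|>C\text{ for all }i\}
\]
is thus a connected covering space of $\Omega$. The subgroup $\SL_2^m$
gives a finite surjection $(T_1')^m\to T'$. So the preimage $\Omega'$ of
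$\Omega$ in $T'$ is also a connected covering space.

The group $\pi_1(\Omega')$ is an $S_m$-stable subgroup of
$\pi_1(\Omega)=\Z^m$. Apply Theorem~\ref{winding} to the first factor of
$\Sp_6\times\SL_2^{m-3}$, and take general constants with large
eigenvalues in the others. As before, this shows that $\pi_1(\Omega')$
contains the coroot of $2\epsilon_3$, which is a standard basis vector.
Hence $\Omega'=\Omega$, and $T'=T$.
\end{proof}

\section{Special linear groups, I: extensions and ramification}

In this section and the next, $G=\SL_n$ with $n\ge1300$. By
Theorem~\ref{linear}(ii) we may assume that $w\in[F,F]$. We also take $w$
cyclically reduced, and let $N$ now denote its length. We use the
symplectic case to produce many affine lines in $Z$ along which $Z\to Y$
is \'etale.

By a \emph{module} of dimension $b$ we mean a point $V\in\SL_b^d$, viewed
as a representation of $F$. Then $\chi(V)$ is the characteristic
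polynomial $p_V$ of $w$ on $V$. We call $V$ \emph{submersive} if $\chi$ is
a submersion at $V$. An \emph{extension} of $U$ by $\sigma$ is a block
triangular module with submodule $\sigma$ and quotient $U$; it is given by
an arbitrary $d$-tuple $u$ of off-diagonal blocks. A point is
\emph{generic} over a countable field if it lies on no proper subvariety
defined over that field. If no field is named, we mean $\overline\Q$.

The group $F$ acts on $\End V$ by conjugation. The differential of the
word map at $V$ is $(X_i)\mapsto\sum_i(\partial w/\partial x_i)X_i$, where
$\partial w/\partial x_i\in\Z F$ are the Fox derivatives. Let $D_i$ be the
image of $\partial w/\partial x_i$ under $g\mapsto g^{-1}$. The
annihilator of the image of the differential, under the trace form, is
\[
K(V)=\{A\in\End V: D_iA=0\text{ for all }i\}.
\]
It contains the scalars, since $w\in[F,F]$. Its elements commute with $w$,
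since the image contains the directions tangent to the conjugacy class.
An element of $K(V)$ which preserves a submodule $V'$ induces elements of
$K(V')$ and $K(V/V')$.

If $w$ acts as a cyclic matrix, then $V$ is submersive if and only if
$K(V)=\C$, because $\SL_b\to Y$ is a submersion at cyclic matrices. By
Borel's theorem and generic smoothness, a generic module of dimension at
least $2$ has these properties.

\begin{lemma}\label{fixed-vector}
Let $E'$ be a general extension of the trivial module $\C$ by a general
module $V'$ of dimension $3$. Then $1\in\C$ has a unique lift $\xi\in E'$
fixed by $w$, and $D_i\xi\ne0$ for some $i$.
\end{lemma}

\begin{proof}
By Borel's theorem, $w-1$ is invertible on a general $V'$, which gives
$\xi$. The last assertion is an open condition, so one example suffices.

Let $V$ be a generic module of dimension $2$, and let
$V_0=\mathfrak{sl}(V)$. The fixed space of $w$ on $V_0$ is a line $\C\nu$.
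As $K(V)=\C$, some $D_i\nu$ is non-zero. For the same reason, evaluation
at $w$ maps the space of $V_0$-valued cocycles onto $V_0$. Choose a
cocycle whose value at $w$ is not in $(w-1)V_0$. In the corresponding
extension $E_0$ of $\C$ by $V_0$, the fixed space of $w$ is still $\C\nu$.
As a general $E'$ tends to $E_0$, the line $\C\xi$ must therefore tend to
$\C\nu$. So eventually $D_i\xi\ne0$.
\end{proof}

\begin{lemma}\label{coupling}
Let $U$ be a module of dimension $a$ defined over a countable
algebraically closed field $k$, and let $b\ge3a+2$. Let $E$ be the
extension of $U$ by $\sigma$ given by $u$, where $\dim\sigma=b$ and
$(\sigma,u)$ is generic over $k$. Then every $A\in K(E)$ preserves
$\sigma$. If the endomorphism of $U$ induced by $A$ commutes with $F$,
then $A$ is a scalar.
\end{lemma}

\begin{proof}
The polynomials $p_U$ and $p_\sigma$ are coprime. So $\sigma$ has a unique
$w$-stable complement, and $A$ preserves both. For $B\in\End_F U$, let
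$\tilde B$ be the operator equal to $0$ on $\sigma$ and to $B$ on the
complement. Since $K(\sigma)=\C$, we may subtract a scalar and assume
$A=\tilde B$. It remains to show that $B\mapsto(D_i\tilde B)_i$ is
injective on $\End_FU$.

This is an open condition, defined over $k$, on the pairs $(\sigma,u)$
with $p_\sigma$ prime to $p_U$. To see that it can be satisfied, take
\[
E=(U\otimes E')\oplus\sigma'',\qquad \sigma=(U\otimes V')\oplus\sigma'',
\]
with $E'$ as in Lemma~\ref{fixed-vector} and $\sigma''$ general of
dimension $b-3a\ge2$. Coprimality holds by Borel's theorem. If
$\eta\colon E'\to\C$ is the projection, then $\tilde B=B\otimes\xi\eta$.
Both $B$ and $\eta$ are $F$-invariant, so
$D_i\tilde B=B\otimes(D_i\xi)\eta$, and injectivity follows.
\end{proof}

Define a family $V(t)$ of two-dimensional modules by
\[
x_i\mapsto g_i\begin{pmatrix}1&t\\0&1\end{pmatrix}g_i',
\]
with general $g_i,g_i'\in\SL_2(\overline\Q)$. Let $\Delta(t)$ be the trace
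of $w$ on $V(t)$. Up to sign, its coefficient of $t^N$ is a product of
lower left entries of matrices $g_i'g_j$, $(g_j'g_i)^{-1}$ and, for
$i\ne j$, $g_i'g_j'^{-1}$ and $g_i^{-1}g_j$. Hence $\deg\Delta=N$.

\begin{cor}\label{pairs}
Let $E$ be as in Lemma~\ref{coupling}, and let $t$ be transcendental.

(i) If $U=V(t)$, then $E$ is submersive.

(ii) If $U$ is $V(t+\epsilon)$ over $\C[\epsilon]/(\epsilon^2)$, regarded
as a complex module of dimension $4$, then $E$ is submersive.

(iii) For any $U$, the $b$ simple eigenvalues of $w$ coming from $\sigma$
have linearly independent differentials at $E$.
\end{cor}

\begin{proof}
As $\Delta(t)\ne\pm2$ and $\Delta'(t)\ne0$, we have $K(V(t))=\C$, and $w$
is cyclic on $U$ and on $E$ in cases (i) and (ii). So (i) follows from
Lemma~\ref{coupling}.

In (ii), an element of $K(U)$ is a polynomial in $w$, hence is
$\C[\epsilon]$-linear. Modulo $\epsilon$ it lies in $K(V(t))$, so it has
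the form $c+\epsilon B$ with $c\in\C$. Then $B\in K(V(t))$ is also a
scalar. Thus $K(U)$ commutes with $F$, and Lemma~\ref{coupling} applies.

In (iii), a linear relation gives a combination of the corresponding
spectral projections which lies in $K(E)$. It induces $0$ on $U$, so it is
zero by Lemma~\ref{coupling}.
\end{proof}

We shall combine such extensions as follows. Let $E$ be an extension of
$\bigoplus U_i$ by $\bigoplus\sigma_j$, where the polynomials $p_{U_i}$
and $p_{\sigma_j}$ are pairwise coprime. Let $E_{ij}$ be the subquotient
which extends $U_i$ by $\sigma_j$. Multiply the generators by elements of
$\SL(\sigma_j\oplus U_i)$. The result is still block triangular, with the
other $\sigma$'s first and the other $U$'s last. Hence only the factor
$p_{U_i}p_{\sigma_j}$ of $p_E$ changes, and it changes exactly as it does
for $E_{ij}$. In particular:
\begin{equation}\label{glue}
\parbox{0.8\textwidth}{if the pairs $(i,j)$ with $E_{ij}$ submersive form
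a connected graph on the set of all blocks, then $E$ is submersive.}
\end{equation}

Since $Z$ is normal, its analytic germs are irreducible. So $Z\to Y$ is
\'etale at any point through which it has a local section, and in
particular at the image of a submersive module. We need a variant in
which one direction is missing.

\begin{lemma}\label{local}
Let $z\in Z$, and let $(x,v)\in\C\times\C^{n-2}$ be holomorphic
coordinates on $Y$ centered at the image of $z$. Let $\zeta$ be a section
over the $x$-axis with $\zeta(0)=z$, such that $Z\to Y$ is \'etale at
$\zeta(x)$ for small $x\ne0$. Suppose there is a holomorphic germ
$\psi\colon(\C\times\C^{n-2},0)\to(Z,z)$ such that $\psi(t,v)$ has second
coordinate $v$, and $\psi(t,0)=\zeta(x(t))$ with $x(t)$ non-constant. Then
$Z\to Y$ is \'etale at $z$.
\end{lemma}

\begin{proof}
The origin is isolated in $\psi^{-1}(z)$, so $\psi$ is finite. The germ
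$(Z,z)$ is irreducible of dimension $n-1$, so $\psi$ is surjective. Thus
$\zeta(x)$ is the only point near $z$ over $(x,0)$. It is unramified for
$x\ne0$, so the local degree of $Z\to Y$ at $z$ is $1$.
\end{proof}

Set $h=44$ and $l=2h-2$. Since $n\ge1300$, we can write
\[
n=2m+b_1+\cdots+b_l,\qquad m\ge h,\quad b_j\in\{14,15\}.
\]
Let $\cS=\prod_j\SL_{b_j}^d$. For $\delta\in\A^m$ and
$\sigma=(\sigma_j)\in\cS$, define a polynomial in $\lambda$ by
\[
y(\delta,\sigma)=\prod_{i=1}^m(\lambda^2-\delta_i\lambda+1)
\prod_{j=1}^l p_{\sigma_j}(\lambda)\in Y.
\]
Restrict a function $f\in\C[Z]$ to $\Sp_{2m}^d\times\cS$. For fixed
$\sigma$, it is integral over the coefficients of the characteristic
polynomial of $w$ in $\Sp_{2m}$. By Section~4, it is a polynomial in
them. We thus obtain a morphism
\[
\zeta\colon\A^m\times\cS\to Z
\]
lifting $y$ and defined over $\overline\Q$. If $\Delta(t_i)=\delta_i$ for
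all $i$, then $\zeta(\delta,\sigma)$ is the image of
$\bigoplus V(t_i)\oplus\bigoplus\sigma_j$. By invariance under conjugation
and continuity, it is also the image of every filtered module with this
associated graded module.

\begin{prop}\label{codim}
For generic $\sigma$, the set of $\delta\in\A^m$ such that $Z\to Y$ is not
\'etale at $\zeta(\delta,\sigma)$ has codimension at least $2$.
\end{prop}

\begin{proof}
Call $(\delta,\sigma)$ \emph{good} if $Z\to Y$ is \'etale at
$\zeta(\delta,\sigma)$. This is an open condition defined over
$\overline\Q$. A generic point is good, by Corollary~\ref{pairs}(i) and
(\ref{glue}). We must find a good point on each irreducible hypersurface
$D\subset\A^m\times\cS$ over $\overline\Q$ which dominates $\cS$.

We may assume that the equation of $D$ involves $\delta_1$. At a generic
point $(\delta,\sigma)$ of $D$, the tuple
$(\delta_2,\ldots,\delta_m,\sigma)$ is then generic. There are two cases.

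\smallskip
\noindent\emph{Case 1: $\lambda^2-\delta_1\lambda+1$ shares a root with
another factor of $y(\delta,\sigma)$.}
Either $D$ is a hyperplane $\delta_1=\delta_i$, or it lies in the
hypersurface on which this quadratic shares a root with some
$p_{\sigma_j}$. The latter hypersurface is finite over the space of the
coordinates other than $\delta_1$, and it is irreducible by
Lemma~\ref{weyl} for $\SL_{b_j}$. So in that event it equals $D$.

We may therefore consider the point of $D$ given by
\[
\delta_1=\delta_i=\Delta(t),\qquad\text{respectively}\qquad
\delta_1=\Delta(t),\quad \sigma_j=V(t)\oplus\sigma',
\]
with $t$, $\sigma'$ and all other data generic. Replace the two copies of
$V(t)$ by $U=V(t+\epsilon)$, and form a generic extension of the sum of
$U$ and the other two-dimensional blocks by the sum of the remaining
blocks. Since $\dim\sigma'\ge12$, Corollary~\ref{pairs} shows that all
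pairs are submersive, except possibly $(U,\sigma')$. By (\ref{glue}), the
point is good.

\smallskip
\noindent\emph{Case 2: there is no common root.}
Choose $t_i$ with $\Delta(t_i)=\delta_i$, and let $k$ be the algebraic
closure of $\Q(\delta_1)$. As $\sigma_1$ and $\sigma_2$ are independent,
no transcendental number is algebraic over both
$\overline\Q(\sigma_1)$ and $\overline\Q(\sigma_2)$. So one of them, say
$\sigma_1$, is generic over $k$. Fix generic off-diagonal blocks, and let
$E(t)$ be the extension of $V(t_1+t)\oplus\bigoplus_{i\ge2}V(t_i)$ by
$\bigoplus\sigma_j$.

A point of $Y$ near $y(\delta,\sigma)$ factors as
$(\lambda^2-(\delta_1+x)\lambda+\kappa)\,q(\lambda)$, where $q$ has $n-2$
simple roots. As coordinates we take $x$ and the vector $v$ of changes in
the logarithms of these roots. The map $v\circ\chi$ is a submersion at
$E(0)$. Indeed, the pairs $(i,j)$ with $i\ge2$ give all tangent vectors
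with coordinate sum zero. By Corollary~\ref{pairs}(iii), the pair $(1,1)$
gives one with non-zero sum.

Since $v$ vanishes on all $E(t)$, the implicit function theorem extends
$E(t)$ to a holomorphic family $E(t,v)$ with second coordinate $v$. Let
$\psi$ be its image in $Z$. All but finitely many points of the
$\delta_1$-axis through $(\delta,\sigma)$ are good, and
$x(t)=\Delta(t_1+t)-\delta_1$ is non-constant. By Lemma~\ref{local},
$(\delta,\sigma)$ is good.
\end{proof}

\section{Special linear groups, II: growth at infinity}

We now show that the cover $Z\to Y$ is invariant under a large group of
translations of the affine space $Y$, and deduce that it is trivial. The
first step is in the spirit of results on formal functions along
subvarieties with ample normal bundle \cite{Ha}, but only Cauchy's
estimates are needed.

Call the coefficient of $\lambda^i$ \emph{inner} if $h\le i\le n-h$, and
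call the other $2h-2$ coordinates on $Y$ \emph{outer}. Fix a generic
$\sigma$ and a general line $\delta_i=a_is+a_i'$ in $\A^m$, so that the
$a_i$ are distinct and non-zero. Write $y(s)$ and $\zeta(s)$ for the
corresponding curves in $Y$ and $Z$. By Proposition~\ref{codim}, $Z\to Y$
is \'etale at $\zeta(s)$ for every $s\in\C$.

\begin{prop}\label{polydisc}
For large $|s|$, the map $Z\to Y$ has a holomorphic section through
$\zeta(s)$ over the polydisc
\[
\Bigl\{\,y(s)+\sum_{i=h}^{n-h}v_i\lambda^i : |v_i|<|s|\Bigr\}.
\]
\end{prop}

\begin{proof}
Implied constants may depend on everything except $s$ and $v$. Choose
$t_i$ with $\Delta(t_i)=\delta_i$, so that $|t_i|^N\asymp|s|$. Fix generic
off-diagonal blocks, independent of $s$, and let $E$ be the extension of
$\bigoplus V(t_i)$ by $\bigoplus\sigma_j$. It maps to $\zeta(s)$. The
eigenvalues of $w$ on $E$ consist of $m$ large ones asymptotic to $a_is$,
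their inverses, and the roots of the $p_{\sigma_j}$.

The generators and their inverses have norm $O(|s|^{1/N})$ on $E$.
Multiply them on the left by $\exp X_1,\ldots,\exp X_d$, where
$X\in\mathfrak{sl}_n^d$ and $\|X\|\le|s|^{-5}$. This changes $w$ by
$O(|s|^{-4})$.

Draw a circle of radius $c/|s|$ around each eigenvalue, where $c$ is a
small constant. On these circles, the resolvent of each diagonal block of
$w$ is $O(|s|)$. The off-diagonal part of $w$ is also $O(|s|)$, so the
resolvent of $w$ is $O(|s|^3)$. After the perturbation, each circle
therefore still contains exactly one eigenvalue. The changes in the
logarithms of the eigenvalues define a bounded holomorphic map $\phi$ from
the ball $\|X\|\le|s|^{-5}$ to the hyperplane of vectors with sum zero.

\medskip
\noindent{\bf Claim.} The differential $d\phi_0$ has a right inverse $J$
of norm $O(|s|^{16})$.
\smallskip

By the discussion before (\ref{glue}), it is enough to prove this for
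each $E_{ij}$, which has dimension at most $17$. On $E_{ij}$, each
generator and its inverse depend on $t_i$ through a linear term of rank
one, also after the perturbation. Their exterior powers thus have degree
at most $1$ in $t_i$. So the coefficients of the characteristic polynomial
of $w$, and their derivatives with respect to $X$, have degree at most $N$
in $t_i$.

By Corollary~\ref{pairs}(i), some maximal minor of this Jacobian matrix is
a non-zero polynomial in $t_i$. It has size at most $16$, so Cramer's rule
gives a right inverse of norm $O(|s|^{15})$. A tangent vector of norm $1$
in the logarithms of the eigenvalues corresponds to one of norm $O(|s|)$
in the coefficients. This proves the claim.
\medskip

The map $\phi\circ J$ is bounded on a ball of radius
$\varrho\asymp|s|^{-21}$, and its differential at $0$ is the identity. Its
second derivatives are $O(\varrho^{-2})$ on the ball of half that radius.
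Hence it has a holomorphic right inverse on a ball of radius
$\asymp\varrho^2\asymp|s|^{-42}$.

It remains to see how far the roots of $y=y(s)$ move in the polydisc. At a
large root, a root of some $p_{\sigma_j}$, and a small root respectively,
we have
\[
|\lambda\,y'(\lambda)|\asymp |s|^n,\ |s|^m,\ 1,\qquad
\sum v_i\lambda^i=O(|s|^{n+1-h}),\ O(|s|),\ O(|s|^{1-h}).
\]
The ratios of distinct roots are bounded away from $1$, and $m\ge h$. By
Rouch\'e's theorem, the logarithm of each root changes by
$O(|s|^{1-h})=O(|s|^{-43})$. The changes sum to zero, since the constant
term is fixed. For large $|s|$ the polydisc therefore lifts
holomorphically to $\SL_n^d$, and so to $Z$.
\end{proof}

The outer coordinates generate the same ring as the functions
$\tr w^{\pm j}$, $1\le j<h$. Let $\pi(V)\in\A^{2h-2}$ be the vector of
these traces on a module $V$; it is additive in direct sums. The next
lemma is the argument of \cite[Theorem~3.3]{LS}, applied to a vector
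group.

\begin{lemma}\label{outer}
The Stein cover $Z_0$ of $\pi\colon\SL_n^d\to\A^{2h-2}$ is trivial.
\end{lemma}

\begin{proof}
Write $n=n_1+n_2$ with $n_1,n_2\ge2h$. By Borel's theorem, $\pi$ is
dominant on each $\SL_{n_i}^d$. Let $B_0$ be the branch locus of $Z_0$,
and let $B_1$ be that of the Stein cover $Z_1$ for $\SL_{n_1}^d$. For each
module $V_2$ of dimension $n_2$, the map $V_1\mapsto V_1\oplus V_2$
induces a finite surjection $Z_1\to Z_0$ over the translation by
$\pi(V_2)$. So $B_0\subset B_1+\pi(V_2)$ for all $V_2$, which forces
$B_0=\emptyset$. Affine space is simply connected, so $Z_0$ is trivial.
\end{proof}

We are ready to finish the linear case.

\begin{proof}[Proof of Theorem~\ref{linear}(i)]
The partial derivatives with respect to the inner coordinates extend to
commuting derivations of $\C(Z)$. Let $f\in\C[Z]$, and let $\partial^\nu$
be a monomial in these derivations. The function $\partial^\nu f$ is
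regular wherever $Z\to Y$ is \'etale. Hence $\partial^\nu f(\zeta(s))$ is
a polynomial in $s$.

As $f$ is integral over $\C[Y]$, it is $O(|s|^e)$ on the section given by
Proposition~\ref{polydisc}, where the exponent $e$ depends only on $f$.
Cauchy's estimates give
\[
\partial^\nu f(\zeta(s))=O(|s|^{e-|\nu|}).
\]
For $|\nu|>e$ this polynomial is therefore zero. So on the section $f$ is
a polynomial in $v$ of degree at most $e$, and for $|\nu|>e$ the function
$\partial^\nu f$ vanishes on the section near $\zeta(s)$.

As $\sigma$, the line and $s$ vary, these pieces of sections are Zariski
dense in $Z$. To see this, it is enough to check that
$\sigma\mapsto\sum_j\pi(\sigma_j)$ is dominant. On $\SL_b$ with $b\ge3$,
the traces of distinct integer powers are linearly independent. By
Borel's theorem, $\pi(\SL_{b_j}^d)$ therefore lies in no affine
hyperplane, and its tangent spaces span $\C^{2h-2}$. There are $l=2h-2$
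summands, so we can choose one tangent space from each in such a way that
together they span. This proves dominance.

Thus $\partial^\nu f=0$ in $\C(Z)$ for all $|\nu|>e$. Consequently $f$ is
a polynomial in the inner coordinates, with coefficients killed by all our
derivations. The minimal polynomial over $\C(Y)$ of such a coefficient is
also killed by them, so it involves only the outer coordinates. By
Lemma~\ref{outer}, the coefficient is itself a rational function of the
outer coordinates. Hence $f\in\C(Y)$, so $Z=Y$, and Lemma~\ref{criterion}
completes the proof.
\end{proof}

\section{Finite simple groups}

The passage from geometry to counting is standard; compare
\cite[Lemma~2.2]{LS} and \cite[\S2]{LST}.

\begin{proof}[Proof of Corollary~\ref{finite}]
Let $\cG$ be the simply connected Chevalley scheme of type $\Phi$ over
$\Z$, of relative dimension $D$. Let $\cU\subset\cG$ be the largest open
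set over which the fibers of $w\colon\cG^d\to\cG$ are geometrically
irreducible of dimension $(d-1)D$. These conditions are constructible
\cite[9.5.5, 9.7.7]{EGA}. By Theorems~\ref{main} and~\ref{linear}, they
hold at the generic point. So $\cU$ meets the fiber over $p$ for all
$p\ge p_0$, and we take $p_0\ge5$.

Write $\Gamma=G(\F_q)/Z(G(\F_q))$, where $G$ is a form of $\cG$ over
$\F_q$. The set $\cU$ is stable under the automorphism scheme of $\cG$, so
it defines a dense open subset $\cU_G$ of $G$. The compactly supported
Betti numbers of $G\setminus\cU_G$ and of the fibers of $w$ do not depend
on the form, and are bounded in terms of $w$ and $\Phi$. The Lefschetz
trace formula and Deligne's bound on weights \cite[3.3.1]{De} now give
\[
|(G\setminus\cU_G)(\F_q)|=O(q^{D-1}),\qquad
|w^{-1}(g)(\F_q)|=q^{(d-1)D}\bigl(1+O(q^{-1/2})\bigr)
\]
for $g\in\cU_G(\F_q)$. Hence $\delta_w(G(\F_q))=O(q^{-1/2})$. Passing to a
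quotient group does not increase $\delta_w$.
\end{proof}

\end{document}
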